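\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Strong openness for Griffiths semi-positive metrics]
{Strong openness and coherence for Griffiths semi-positive singular metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{strong openness, Griffiths positivity, multiplier submodule sheaf,
plurisubharmonic function, quasi-monomial valuation}


\begin{abstract}
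In this article, we extend the strong openness theorem of Guan and Zhou from
plurisubharmonic weights to all Griffiths semi-positive singular metrics on
holomorphic vector bundles. No Nakano-type positivity and no condition on the
singularities is assumed. We obtain the sharp order of decay in the lower bound for the
volume of the set where a holomorphic section has large norm, and we prove Inayama's
conjecture that the multiplier submodule sheaf is coherent. The results hold for every
exponent $p>0$ and for convex Finsler metrics. They rest on a characterization of
quasi-monomial valuations by a one-sided Lipschitz property of the log discrepancy.
\end{abstract}

\maketitle

\section{Introduction}

Coherence and strong openness are two basic properties of multiplier ideal sheaves.
Both were first proved by $L^2$ estimates for the $\bar\partial$ equation. On a vector
bundle these estimates require Nakano positivity. The notion of positivity that is
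defined by plurisubharmonic (psh) functions, and that passes to quotients, is the weaker
one of Griffiths. In the present paper, we show that Griffiths positivity suffices for
both properties.

\subsection{Outline of the main results and organization}

The remainder of this section states the results on strong openness, volume growth,
coherence and valuations. Section 2 collects lemmas. Section 3 states four
propositions, which are proved in Section 4. The main theorems are deduced from them in
Section 5.

\subsection{Strong openness for vector bundles}

Let $X$ be a complex manifold of dimension $n$. For a psh function $\varphi$, let
$\cI(\varphi)$ be the sheaf of holomorphic germs $f$ with $|f|^2e^{-\varphi}$ locally
integrable. Guan and Zhou \cite{GZ14,GZ15} proved Demailly's strong openness conjecture
$$\cI(\varphi)=\bigcup_{\varepsilon>0}\cI((1+\varepsilon)\varphi).$$
This followed work of Favre--Jonsson \cite{FJ} and Jonsson--Musta\c{t}\u{a}
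\cite{JM12,JM14} in dimension two, and of Berndtsson \cite{Be13} for
$\cI(\varphi)=\cO_X$. Other proofs are in \cite{Hi,Le}, and sharp effective versions are
in \cite{Gu,Ta}.

Let $E\to X$ be a holomorphic vector bundle of rank $r$. By a \emph{Griffiths
semi-positive singular metric} $h$ on $E$ we mean a family of seminorms $|\cdot|_{h^*}$
on the fibres of $E^*$, which are norms over almost every point, such that
$\log|\xi|_{h^*}$ is psh for every nonzero local holomorphic section $\xi$ of $E^*$. We
put
$$|s|_h=\sup\{|\xi(s)|:|\xi|_{h^*}\le1\}.$$
For Hermitian seminorms this is the usual definition \cite{BP,PT}, but we allow
arbitrary seminorms. For $p>0$, let $\cE^p(h)\subset\cO(E)$ be the sheaf of germs $s$
with $|s|_h^p$ locally integrable. The \emph{multiplier submodule sheaf} is
$\cE(h)=\cE^2(h)$.

Strong openness of $\cE(h)$ was proved under Nakano-type hypotheses by Lempert
\cite{Le} and by Liu, Xiao, Yang and Zhou \cite{LXYZ}. Wu \cite{Wu} proved it for
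metrics that reduce to finitely many scalar weights on a modification, and showed that
a Griffiths semi-positive metric need not have this form. The following question is
recorded as open in \cite[Remark 1.5]{Li}.

\medskip
\emph{\textbf{Question:} Does $\cE(h)$ have the strong openness property for every
Griffiths semi-positive singular Hermitian metric $h$?}
\medskip

Our first theorem answers it affirmatively.

\begin{Theorem}\label{t:open}
Let $h$ be a Griffiths semi-positive singular metric on $E$, and let $p>0$. Then
$$\cE^p(h)=\bigcup_{q>p}\cE^q(h).$$
If $h_1\ge h_2\ge\cdots$ are Griffiths semi-positive singular metrics converging to $h$
almost everywhere, then
$$\cE^p(h)=\bigcup_j\cE^p(h_j).$$
\end{Theorem}

In particular $\cE(h)=\bigcup_{\varepsilon>0}\cE(he^{-\varepsilon\chi})$ for every psh
function $\chi$, and $\cE(h)=\bigcup_{\varepsilon>0}\cE(h(\det h)^\varepsilon)$ if $h$
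is Hermitian. The case $r=1$, $p=2$ is the main theorem of \cite{GZ14}.

\subsection{Volume growth}

For a nonzero holomorphic germ $s$ of $E$ at $o\in X$, put
$$p_o(s)=\sup\{p>0:|s|_h^p\text{ is integrable near }o\}.$$
Let $\mu$ be Lebesgue measure in local coordinates. Theorem \ref{t:open} will follow
from a quantitative statement.

\begin{Theorem}\label{t:vol}
Let $h$ be a Griffiths semi-positive singular metric, and assume $p_o(s)<\infty$. Then
for every small neighborhood $V$ of $o$,
$$\liminf_{\lambda\to\infty}\lambda^{p_o(s)}\,\mu(\{x\in V:|s(x)|_h>\lambda\})>0.$$
\end{Theorem}

The example $|s|_h=|z_1|^{-1}$ shows that this order is optimal. For $h$ a scalar
multiple of the identity matrix, one recovers the volume conjectures of
Demailly--Koll\'ar \cite{DK} and Jonsson--Musta\c{t}\u{a} \cite{JM14}. These were proved
in \cite{GZ14}, and with sharp constants in \cite{Gu,BGY}.

\subsection{A conjecture of Inayama}

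Nadel \cite{Na} proved that $\cI(\varphi)$ is coherent. Inayama \cite[Conjecture
1.1]{In} proposed the following extension.

\medskip
\emph{\textbf{Coherence conjecture:} If $h$ is a Griffiths semi-positive singular
Hermitian metric, then $\cE(h)$ is coherent.}
\medskip

He proved it when the unbounded locus of $\det h$ is discrete. Zou proved it when
$\det h$ has analytic singularities, and Yang when $(\det h)^2$ is locally integrable
outside a discrete set; see \cite[Remark 4.6]{LZ}. Other known cases, including Nakano
semi-positive metrics, are reviewed in \cite{Wu}. We prove the conjecture in full.

\begin{Theorem}\label{t:coh}
For every Griffiths semi-positive singular metric $h$ and every $p>0$, the sheaf
$\cE^p(h)$ is coherent.
\end{Theorem}

\begin{Corollary}\label{c:app}
Over each relatively compact open subset of $X$ one has $\cE^p(h)=\cE^q(h)$ for some
$q>p$. For each holomorphic section $s$, the set $\{x:p_x(s)\le p\}$ is analytic.
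\end{Corollary}

\subsection{A characterization of quasi-monomial valuations}

We follow the valuative approach to openness of \cite{FJ,BFJ,JM14}. Jonsson and
Musta\c{t}\u{a} reduced scalar strong openness to their conjecture \cite[Conjecture
7.4]{JM12} on valuations computing asymptotic jumping numbers. Such a valuation minimizes
$$A(v)+v(\mathfrak q)-c\,v(\mathfrak a_\bullet),$$
where $A$ is the log discrepancy, $\mathfrak q$ is an ideal and $\mathfrak a_\bullet$ is
a graded sequence of ideals. The conjecture says that it is quasi-monomial. Xu \cite{Xu}
proved that a quasi-monomial one exists when $\mathfrak q$ is trivial. The full
conjecture was recently proved by Bao, Guan, Mi, Sun, Yuan and Zhou \cite{BGMSYZ}.

For a vector bundle, $\log|s|_h$ is a difference of two psh functions, and the ideal
$\mathfrak q$ is replaced by a psh function with arbitrary singularities. We therefore
need the following more general result. The terminology is recalled in Section
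\ref{s:val}.

\begin{Theorem}\label{t:val}
Let $R$ be an excellent regular domain containing $\Q$, and let $v$ be a nontrivial
valuation on $R$ with $A(v)<\infty$. Then $v$ is quasi-monomial if and only if there are
$C,\varepsilon_0>0$ such that, for all $\varepsilon\in[0,\varepsilon_0]$ and all
valuations $w$ on $R$,
\begin{equation}\label{e:lip}
(1-\varepsilon)v\le w\le(1+\varepsilon)v\ \text{ on }R
\quad\Longrightarrow\quad A(w)\ge A(v)-C\varepsilon.
\end{equation}
\end{Theorem}

The minimizers above clearly satisfy \eqref{e:lip}, so this also gives another proof of
the conjecture of Jonsson and Musta\c{t}\u{a}. The proof in \cite{BGMSYZ} uses strong
openness, Skoda's division theorem and a count in the value semigroup. Ours also ends
with a count of values. Its main step is an elementary induction on the dimension by
means of resultants.

\subsection{Some examples}

The following examples, near $0\in\C$, show the limits of these results.

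(1) Openness fails for general differences of psh functions. The function
$\exp(-\log(-\log|z|)-\log|z|)$ lies in $L^2$ and in no $L^q$ with $q>2$.

(2) Finite rank is necessary (compare \cite{Le}). For
$h=\operatorname{diag}(|z|^{-2+2/j})_{j\ge1}$ and $s=(2^{-j})_{j\ge1}$, the function
$|s|_h$ lies in $L^2$ and in no $L^q$ with $q>2$.

(3) The lower semicontinuity of singularity exponents \cite{DK,GZ14} does not extend to
higher rank. Let $|\xi|_{h_t^*}^2=|z\xi_1+t\xi_2|^2+|z\xi_2|^2$ and $s=(1,0)$. Then
$|s|_{h_t}^2=|z|^{-2}+|t|^2|z|^{-4}$. So $p_0(s)=2$ for $t=0$, while $p_0(s)=1$ for
$t\ne0$.

\section{Some lemmas used in the proofs of the main theorems}

Psh functions are assumed not to be identically $-\infty$. We write $a\lesssim b$ for
$a\le Cb$, and $a\asymp b$ if also $b\lesssim a$. We use Grauert's direct image theorem
and the strong Noetherian property \cite{De}. The latter says that an increasing sequence
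of coherent subsheaves of a coherent sheaf is locally stationary.

\subsection{Valuations and log discrepancy}\label{s:val}

All valuations are real valued. Let $R$ be as in Theorem \ref{t:val}, and let
$S=\operatorname{Spec}R$. A valuation \emph{on $R$} is a valuation of its fraction field
that is nonnegative on $R$. A \emph{model} $(Y,D)$ consists of a proper birational
morphism $Y\to S$ with $Y$ regular, and a reduced simple normal crossing divisor $D$
containing the exceptional locus. The log discrepancy is
$$A(v)=A_S(v)=\sup_{(Y,D)}v(K_{Y/S}+D).$$
We call $v$ \emph{quasi-monomial} if, on some model, it is monomial in local equations
$y_1,\dots,y_d$ of components of $D$ at a generic point of their intersection. Its
\emph{weights} are $\alpha_i=v(y_i)>0$. We use the following facts from \cite[Sections 3
and 5]{JM12}.

\begin{itemize}
\item[(V1)] $A$ is homogeneous, positive on nontrivial valuations, and lower
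semicontinuous for pointwise convergence. One has $A_S(v)=A_Y(v)+v(K_{Y/S})$. If $v$ is
monomial on $(Y,D)$, then $A(v)=\sum\alpha_i+v(K_{Y/S})$.

\item[(V2)] Let $\mathfrak p$ be the center of $v$, and $k_v$ its residue field. Then
$$\operatorname{rat.rk}v+\operatorname{trdeg}(k_v/k(\mathfrak p))\le\dim R_{\mathfrak p},$$
with equality if and only if $v$ is quasi-monomial. In that case the model can be chosen
projective over $S$, with weights linearly independent over $\Q$.

\item[(V3)] One has $v\le A(v)\ord_{\mathfrak p}$ on $R_{\mathfrak p}$. Valuations of
finite log discrepancy centered at the closed points of $\widehat{R_{\mathfrak p}}$ and
of $R_{\mathfrak p}$ correspond bijectively by restriction. The correspondence preserves
$A$, the value group and the residue field.
\end{itemize}

\subsection{Log discrepancy and derivations}

Let $k$ be a field of characteristic zero and $K=k(x_1,\dots,x_n)$. Valuations of $K$
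are taken trivial on $k$. For $f_1,\dots,f_n\in K^*$, put
$J(f)=\det(f_i^{-1}\partial_jf_i)$. The next three lemmas are in the spirit of Temkin's
K\"ahler seminorm \cite{Te}. We include direct proofs.

\begin{Lemma}\label{l:jac}
For a valuation $v$ on $k[x]$, one has $A(v)=\sup_f\,(-v(J(f)))$.
\end{Lemma}

\begin{proof}
Given $f$ with $J(f)\neq0$, take a model on which $D$ contains the divisors of the
$f_i$. Then $J(f)\,dx=\bigwedge_i d\log f_i$ is a section of $K_Y+D$. Hence
$-v(J(f))\le v(K_{Y/S}+D)$.

Conversely, given a model, take a closed point in the closure of the center of $v$.
Choose local parameters $y_1,\dots,y_n$ there with $D\subset\{y_1\cdots y_n=0\}$. Then
$-v(J(y))=v(K_{Y/S})+\sum v(y_i)\ge v(K_{Y/S}+D)$.
\end{proof}

We use this formula to define $A$ for all valuations of $K$.

Let $u$ be a valuation of an algebraically closed field $L$, let $a\in L$, and let
$\beta\in\mathbb R$. The Gauss valuation $u_{a,\beta}$ of $L(z)$ is given by
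$$u_{a,\beta}\Big(\sum_l c_l(z-a)^l\Big)=\min_l\,(u(c_l)+l\beta).$$
It satisfies
\begin{equation}\label{e:gauss}
u_{a,\beta}(z-b)=\min\{\beta,u(a-b)\}.
\end{equation}
So it is unchanged when $a$ is moved within the disc $\{b\in L:u(b-a)\ge\beta\}$.

\begin{Lemma}\label{l:der}
Let $F$ be a field of characteristic zero, and let $u$ be a valuation of $\overline F$
that is trivial on $\Q$. Let $\delta$ be a derivation of $F$ with
$u(\delta a)\ge u(a)-c$ for all $a\in F$. Then its unique extension to $\overline F$
satisfies the same inequality.
\end{Lemma}

\begin{proof}
We use induction on the degree of $a$ over $F$. Let $a\notin F$ have minimal polynomial
$P$. Among $0$ and the roots of $P'$, choose $b$ with $\beta=u(a-b)$ maximal. Then
$\beta\ge u(a)$ and $u(b)\ge u(a)$. By induction the inequality holds on $F(b)$.

Write $P=\sum c_l(z-b)^l$, and put $M=u_{b,\beta}(P)$. Since $P(a)=0$, the minimum
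defining $M$ is attained at some $l\ge1$. Therefore $u_{b,\beta}(P')=M-\beta$. By
\eqref{e:gauss} and the choice of $b$, this number equals $u(P'(a))$. Now
$$P'(a)\,\delta(a-b)=-\sum_l\delta(c_l)(a-b)^l,$$
and the right side has value at least $M-c$. So $u(\delta(a-b))\ge\beta-c\ge u(a)-c$. As
also $u(\delta b)\ge u(a)-c$, the lemma follows.
\end{proof}

Write $x=(x',z)$ with $z=x_n$, and $K'=k(x')$.

\begin{Lemma}\label{l:fib}
\begin{enumerate}
\item Let $u$ be a valuation of $\overline{K'}$ with restriction $w'$ to $K'$. Let $w$ be
the restriction of $u_{a,\beta}$ to $K$. Then $A(w)\le A(w')+\beta$.
\item Let $\bar v$ be a valuation of $\overline{K'}(z)$, with restrictions $v$ to $K$ and
$v'$ to $K'$. Then $A(v)\ge A(v')+\sup_{a\in\overline{K'}}\bar v(z-a)$.
\item A valuation of $\bar k(x)$ has the same log discrepancy as its restriction to
$k(x)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
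(1) Assume $A(w')<\infty$, and let $\varepsilon>0$. Choose $f=(f_1,\dots,f_{n-1})$ in
$K'$ with $-w'(J(f))>A(w')-\varepsilon$. Let $\delta_1,\dots,\delta_{n-1}$ be the
derivations of $K'$ dual to the forms $d\log f_i$. By Cramer's rule,
$$\delta_ig/g=J(f_1,\dots,g,\dots,f_{n-1})/J(f),$$
with $g$ in the $i$-th place. So $w'(\delta_ig/g)\ge-\varepsilon$ for $g\in K'^*$. By
Lemma \ref{l:der}, the same bound holds on $\overline{K'}$.

Extend $\delta_i$ to $\overline{K'}(z)$ by $\delta_i(z-a)=0$, and put
$\delta_n=\partial_z$. For every nonzero $g$, the value $u_{a,\beta}(\delta_ig/g)$ is at
least $-\varepsilon$ if $i<n$, and at least $-\beta$ if $i=n$. For
$g_1,\dots,g_n\in K^*$ we have $\det(\delta_ig_j/g_j)=J(g)/J(f)$. Hence
$$-w(J(g))\le A(w')+\beta+(n-1)\varepsilon.$$

(2) Let $c=\sup_{g\in K^*}(-v(\partial_zg/g))$. Taking the first $n-1$ functions in $K'$
in Lemma \ref{l:jac} gives $A(v)\ge A(v')+c$. If $c<\infty$, then Lemma \ref{l:der},
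applied to $\partial_z$ and the element $z-a$, gives $\bar v(z-a)\le c$.

(3) By Lemma \ref{l:jac}, restriction does not increase $A$. For the reverse inequality,
construct $n$ derivations of $k(x)$ as in (1). Extend them to $\bar k(x)$ by Lemma
\ref{l:der}, and use the same determinant identity.
\end{proof}

\subsection{Valuations of psh functions}

We recall Demailly's approximation theorem.

\begin{Lemma}[{\cite[Theorem 4.2 and its proof]{DK}}]\label{l:dem}
Let $\varphi$ be psh on a bounded pseudoconvex domain $U$, let $U'\Subset U$, and let
$m\ge1$. There are finitely many $g_l\in\cO(U)$, with $|g_l|^2e^{-2m\varphi}$ integrable
on $U$, such that
$$\varphi_m:=\frac1m\log\max_l|g_l|\ge\varphi-O(1)\quad\text{on }U'.$$
\end{Lemma}

For a measurable germ $u$ at $o\in\C^n$, finite almost everywhere, put
$$\|u\|=\inf\{\varepsilon>0:e^{2|u|/\varepsilon}\text{ is integrable near }o\}.$$
By H\"older's inequality this is a seminorm where it is finite. It vanishes on bounded
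germs.

For a nonzero ideal $\mathfrak a\subset\cO_o$, let $|\mathfrak a|$ be the maximum of the
moduli of a finite set of generators. Let $\mathcal A$ be the set of germs
$u=\frac1m(\log|\mathfrak a|-\log|\mathfrak b|)+O(1)$, and let $\mathcal D$ be its
closure for $\|\cdot\|$. For such $u$ and a valuation $v$ on $\cO_o$, put
$v(u)=\frac1m(v(\mathfrak a)-v(\mathfrak b))$.

The next lemma adapts the valuative description of integrability in \cite{BFJ,JM14} to
differences of psh functions. All valuations in it have finite log discrepancy.

\begin{Lemma}\label{l:dict}
The set $\mathcal D$ is a real vector space, is closed under maxima, and contains all psh
germs. Each $v$ extends to a continuous linear form on $\mathcal D$, and the following
hold.
\begin{enumerate}
\item $\|u^+\|=\max\{-v(u):A(v)\le1\}$, the trivial valuation being allowed. In
particular, $v(u)\ge-A(v)$ if $e^{2u}$ is integrable near $o$.
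\item $v(\max\{u,u'\})=\min\{v(u),v(u')\}$. If $u\le u'+O(1)$, then $v(u)\ge v(u')$.
\item If $w\le cv$ on $\cO_o$, then $w(\varphi)\le cv(\varphi)$ for every psh germ
$\varphi$.
\item Let $\pi:(\C^n,o)\to(\C^n,o)$ be a finite map or a local chart of a modification.
If $v(f)=v'(f\circ\pi)$ on $\cO_o$, then $u\circ\pi\in\mathcal D$ and
$v'(u\circ\pi)=v(u)$ for all $u\in\mathcal D$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $u\in\mathcal A$. On a suitable model, $u$ has the singularities of a divisor
$\sum a_iD_i$, and $K_{Y/S}=\sum k_iD_i$. Changing variables gives
$$\|u^+\|=\max\{0,\ \max_i(-a_i/(k_i+1))\}.$$
Hence $-v(u)\le\|u^+\|\,v(K_{Y/S}+D)\le\|u^+\|A(v)$. The value $\|u^+\|$ is attained at
the trivial valuation or at some $\ord_{D_i}/(k_i+1)$. This proves (1) on $\mathcal A$.
It also gives $|v(u)|\le A(v)\|u\|<\infty$, so $v$ is well defined on $\mathcal A$ and
extends to $\mathcal D$.

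The set $\mathcal A$ is a $\Q$-vector space closed under maxima, and (2) is clear on it.
Passing to the closure gives (2) and the stated structure of $\mathcal D$. Lemma
\ref{l:dem} gives $\|\varphi-\varphi_m\|\le1/m$. Thus $\varphi\in\mathcal D$ and
$v(\varphi)=\lim v(\varphi_m)$, which proves (3).

By (V1), the set $\{A\le1\}$ is closed in the product
$\prod_{f\ne0}[0,\|\log|f|\|]$, so it is compact. On this set $v\mapsto v(u)$ is a
uniform limit of continuous functions for each $u\in\mathcal D$. This proves (1) in
general.

Statement (4) is clear on $\mathcal A$. A small negative power of the modulus of the
Jacobian of $\pi$ is integrable. So a change of variables and H\"older's inequality give
$\|u\circ\pi\|\le C\|u\|$, and (4) follows by continuity.
\end{proof}

Write the coordinates as $(y,\zeta)\in\C^d\times\C^{n-d}$. For
$\alpha\in\mathbb R_{>0}^d$, put
$$v_\alpha\Big(\sum_mf_m(\zeta)y^m\Big)=\min\{\langle\alpha,m\rangle:f_m\not\equiv0\},
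\qquad\ell=\max_i\frac{\log|y_i|}{\alpha_i}.$$
Then $A(v_\alpha)=\sum\alpha_i$ and $v_\alpha(\ell)=1$. The following is the usual
Schwarz lemma for Kiselman numbers.

\begin{Lemma}\label{l:schwarz}
If $\varphi\le0$ is psh on the unit polydisc $\Delta^n$, then
$\varphi\le v_\alpha(\varphi)\,\ell$ where $y\neq0$. In particular, for $D=\{y_1=0\}$,
the function $\varphi-\ord_D(\varphi)\log|y_1|$ extends across $D$ as a psh function.
\end{Lemma}

\begin{proof}
Fix $\zeta$, and let $M(t)=\sup\{\varphi(y,\zeta):\ell(y)\le-t\}$ for $t>0$. This
function is nonpositive, and it is convex or identically $-\infty$. Lemma \ref{l:dem}
and the Taylor expansions of the $g_l$ give $M(t)\le-v_\alpha(\varphi_m)t+O(1)$ as
$t\to\infty$. So all slopes of $M$ are at most $-v_\alpha(\varphi)$, and
$M(t)\le-v_\alpha(\varphi)t$. The last assertion follows from the case $d=1$, since the
function in question is psh off $D$ and bounded above.
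\end{proof}

\subsection{Griffiths semi-positive metrics}

Let $h$ be a Griffiths semi-positive singular metric on the trivial bundle of rank $r$
over a neighborhood of the closure of a polydisc $U$. Write
$$N(\xi)=|\xi|_{h^*},\qquad
\varphi_h(x)=-\tfrac12\log\vol\{\xi\in\C^r:N(x,\xi)<1\}.$$

The function $\log N$ is psh on $U\times\C^r$. Indeed, $N$ is locally uniformly
Lipschitz in $\xi$, hence upper semicontinuous, and every complex line lies in a fibre or
in the graph of an affine section. Consequently, pull-backs of $h$ by finite maps and by
modifications are Griffiths semi-positive.

We use a theorem of Berndtsson \cite{Be98}. If $\Phi$ is psh on $U\times\C^r$ and
$\Phi(x,e^{i\theta}\xi)=\Phi(x,\xi)$, then $-\log\int_{\C^r}e^{-\Phi(x,\cdot)}$ is psh
or identically $-\infty$. Taking $\Phi=N^2$ shows that $\varphi_h$ is psh.

\begin{Lemma}\label{l:dc}
\begin{enumerate}
\item Over points where $N$ is a norm, one has
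$e^{\varphi_h}|\xi|\lesssim N(\xi)\lesssim|\xi|$ and
$$\max_{|\sigma_i|_h\le1}|\det(\sigma_1,\dots,\sigma_r)|\asymp e^{\varphi_h},\qquad
\int_{\C^r}|\xi(\sigma)|^2e^{-N(\xi)^2}\asymp|\sigma|_h^2e^{-2\varphi_h}.$$
\item For each nonzero holomorphic section $s$ there is a psh function $\psi_s$ with
$$|s|_h\asymp e^{\psi_s-\varphi_h}\quad\text{almost everywhere}.$$
\item If $h'\ge h$ is Griffiths semi-positive, then
$|s|_{h'}\lesssim e^{\varphi_h-\varphi_{h'}}|s|_h$ almost everywhere.
\end{enumerate}
\end{Lemma}

\begin{proof}
By John's theorem, every norm on $\C^r$ is comparable to a Hermitian one, with constants
depending only on $r$. So pointwise comparisons may be checked for $N(\xi)=|M\xi|$, with
$M$ a bounded matrix. Then $e^{\varphi_h}\asymp|\det M|$ and
$|\sigma|_h=|{}^tM^{-1}\sigma|$, and (1) follows.

For (2) with $r=1$, take $\psi_s=\log|s|$. Let $r\ge2$. Near a point where $s\ne0$,
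choose a holomorphic frame $\xi_1,\dots,\xi_r$ of $E^*$ of determinant one, with
$\xi_1(s)=1$ and $\xi_i(s)=0$ for $i\ge2$. Put
$$\psi_s=-\tfrac12\log\vol\Big\{\tau\in\C^{r-1}:
N\Big(\sum_{i\ge2}\tau_i\xi_i\Big)<1\Big\}.$$
This does not depend on the frame, and it is psh by Berndtsson's theorem. The
$N$-distance from $\xi_1$ to the span of $\xi_2,\dots,\xi_r$ is $1/|s|_h$. Hence
$e^{\varphi_h}\asymp e^{\psi_s}/|s|_h$. By (1) we get $e^{\psi_s}\lesssim|s|$, so
$\psi_s$ extends across $\{s=0\}$.

Replacing $h$ by $h'$ decreases $N$, and hence does not increase $\psi_s$. This gives
(3).
\end{proof}

Put $|\sigma|_{\hat h}=e^{-\varphi_h}|\sigma|_h$. In the smooth Hermitian case, $\hat h$
is a constant multiple of $h\det h$, which is Nakano semi-positive by a theorem of
Demailly and Skoda \cite{DS}. We need two corresponding facts in our setting.

\begin{Lemma}\label{l:hat}
\begin{enumerate}
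\item For almost every $x\in U$ and every $\sigma_0\in E_x$, there is a holomorphic
section $\sigma$ on $U$ with $\sigma(x)=\sigma_0$ and
$\int_U|\sigma|_{\hat h}^2\le C|\sigma_0|_{\hat h}^2$. Here $C$ depends only on $U$ and
$r$.
\item For a psh function $\chi$, the sheaf of holomorphic sections $\sigma$ with
$|\sigma|_{\hat h}^2e^{-\chi}$ locally integrable is coherent.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Extend the function $\xi\mapsto\xi(\sigma_0)$ from $\{x\}\times\C^r$ to
$U\times\C^r$ by the Ohsawa--Takegoshi theorem \cite{OT}, with weight $N^2$. Keep the
part of the extension that is linear in $\xi$. By circular symmetry this does not
increase the $L^2$ norm. Now apply Lemma \ref{l:dc}(1).

(2) In polar coordinates, Lemma \ref{l:dc}(1) reads
$$|\sigma|_{\hat h}^2\asymp\int_{|\xi|=1}|\xi(\sigma)|^2N(\xi)^{-2r-2}.$$
So the sheaf is the direct image of $\cO(1)\otimes\cI((2r+2)\log N+\chi)$ under
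$U\times\mathbb P^{r-1}\to U$. It is coherent by the theorems of Nadel and Grauert.
\end{proof}

\section{Some propositions on valuations and singular metrics}

\subsection{Two propositions used in the proof of Theorem \ref{t:val}}

For valuations $v,w$ of $K=k(x)$, put
$$\dist(v,w)=\sup_{f\in k[x]\setminus k}\frac{|v(f)-w(f)|}{\deg f},$$
where $\deg$ is the total degree.

Fix $v$ with $A(v)<\infty$, and an extension $\bar v$ to $\overline{K'}(z)$. Let $v'$ and
$\bar v'$ be the restrictions to $K'$ and $\overline{K'}$. By Lemma \ref{l:fib}(2),
$$\rho:=\sup_{a\in\overline{K'}}\bar v(z-a)\le A(v)-A(v')<\infty.$$
For $\beta<\rho$, consider the disc
$$B_\beta=\{a\in\overline{K'}:\bar v(z-a)\ge\beta\}.$$
Let $v_\beta$ be the restriction to $K$ of $\bar v'_{a,\beta}$, for any $a\in B_\beta$.
By the roots of $f\in k[x]$ we mean its roots in $\overline{K'}$ as a polynomial in $z$,
counted with multiplicity. Formula \eqref{e:gauss} gives
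\begin{equation}\label{e:roots}
v(f)-v_\beta(f)=\sum_{f(a)=0}(\bar v(z-a)-\beta)^+.
\end{equation}
Together with Lemma \ref{l:fib}(1), this yields
\begin{equation}\label{e:vbeta}
\dist(v_\beta,v)\le\rho-\beta,\qquad A(v_\beta)\le A(v)-(\rho-\beta).
\end{equation}

\begin{Proposition}\label{p:lift}
Assume that there is $\eta\in(0,1]$ with the following property.
\begin{itemize}
\item[$(*)$] For every $\beta<\rho$, some nonconstant $P\in k[x]$ has at least
$\eta\deg P$ roots in $B_\beta$.
\end{itemize}
Then there is a constant $C_\eta$ such that, for every $\varepsilon>0$, each valuation
$w'$ of $K'$ with $\dist(w',v')\le\varepsilon$ has an extension $w$ to $K$ with
$$\dist(w,v)\le C_\eta\varepsilon,\qquad A(w)\le A(w')+\rho.$$
\end{Proposition}

\begin{Proposition}\label{p:affine}
Let $k$ be algebraically closed. Let $v$ be a valuation on $k[x_1,\dots,x_n]$ centered
at the origin, with residue field $k$ and $A(v)<\infty$. Assume that there are
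$C\ge1$ and $\varepsilon_0>0$ such that
\begin{equation}\label{e:calm}
A(w)\ge A(v)-C\dist(w,v)\quad\text{whenever }\dist(w,v)\le\varepsilon_0.
\end{equation}
Then $v$ has rational rank $n$.
\end{Proposition}

\subsection{A proposition used in the proof of Theorem \ref{t:vol}}

Every section $\xi$ of $E^*$ satisfies $|s|_h\ge|\xi(s)|/N(\xi)$. The next proposition
says that, as measured by a monomial valuation, a single holomorphic $\xi$ achieves
equality.

\begin{Proposition}\label{p:dual}
Let $h$ be Griffiths semi-positive near $o\in\C^n$, and let $s$ be a nonzero holomorphic
germ. Let $\alpha_1,\dots,\alpha_d>0$ be linearly independent over $\Q$. Then there is a
holomorphic germ $\xi$ of $E^*$ with $\xi(s)\not\equiv0$ and
$$v_\alpha(\log|s|_h)=v_\alpha(\xi(s))-v_\alpha(\log N(\xi)).$$
\end{Proposition}

\subsection{A proposition used in the proof of Theorem \ref{t:coh}}

Let $D$ be a smooth hypersurface in a complex manifold. At each point of $D$ we have the
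valuation $\ord_D$. For a psh function $\psi$, the number
$\ord_D(\psi)=\lim\ord_D(\psi_m)$ is locally constant along $D$.

\begin{Proposition}\label{p:div}
Let $h$ be Griffiths semi-positive, and let $c\in\mathbb R$. The subsheaf
$\mathcal F_c\subset\cO(E)$ defined by the condition $\ord_D(\log|s|_h)>c$ at the points
of $D$ is coherent.
\end{Proposition}

Here the zero section has order $+\infty$. By Lemma \ref{l:dict}(2), $\mathcal F_c$ is a
sheaf of submodules.

\section{Proofs of the propositions}

\subsection{Proof of Proposition \ref{p:lift}}

Put $\beta=\rho-\varepsilon$, and take $P$ as in $(*)$. Let $D=\deg P$. Let
$a_1,\dots,a_q$ be its roots, so $q\le D$, and let $P_0\in k[x']$ be its leading
coefficient in $z$. Fix an extension $\bar w'$ of $w'$ to $\overline{K'}$. We compare the
positions of these roots for the two valuations $\bar v'$ and $\bar w'$.

\subsubsection*{Step 1: An estimate from resultants}

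Consider pairs $(u,a_j)$ with $u\in\{\bar v',\bar w'\}$. For an integer $L\ge1$, let
$\mathcal T_L$ be the set of finite-valued functions of such pairs that have the form
$$Y(u,a)=\min_l\Big(\frac{u(g_l(a))}m+c_l\Big).$$
Here $m\ge1$ is an integer, the $c_l$ are real, and the $g_l\in k[x]$ are finitely many
polynomials of degree at most $Lm$.

Replacing the $g_l$ by powers, we can give any two such functions the same $m$. It follows
that $\mathcal T_L$ contains the constants and is closed under minima and under addition
of constants. Also $\mathcal T_L+\mathcal T_{L'}\subset\mathcal T_{L+L'}$. We claim that
\begin{equation}\label{e:res}
\Big|\sum_jY(\bar w',a_j)-\sum_jY(\bar v',a_j)\Big|\le3LD\varepsilon
\qquad(Y\in\mathcal T_L).
\end{equation}

Introduce variables $T_l$, and put
$$Q=P_0^{Lm}\prod_j\Big(\sum_lT_lg_l(a_j)\Big).$$
This is the Sylvester resultant in $z$ of $P$ and $\sum T_lg_l$, with formal degrees $q$
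and $Lm$. So its coefficients with respect to $T$ lie in $k[x']$ and have degree at most
$2LmD$. Extend $u$ to $\overline{K'}[T]$ as the Gauss valuation with $u(T_l)=mc_l$. Then
$$u(Q)=Lm\,u(P_0)+m\sum_jY(u,a_j).$$
The two values of $u(Q)$ differ by at most $2LmD\varepsilon$. The two values of $u(P_0)$
differ by at most $D\varepsilon$. This proves \eqref{e:res}.

\subsubsection*{Step 2: Matching finitely many values}

For nonconstant $f\in k[x]$ and $\gamma\le\beta$, put
$$y_{f,\gamma}(u,a)=\frac{u_{a,\gamma}(f)-v_\gamma(f)}{\deg f}.$$
Since $u_{a,\gamma}(f)=\min_l(u(\partial_z^lf(a))+l\gamma)$, this function lies in
$\mathcal T_1$. It vanishes at $(\bar v',a_j)$ whenever $a_j\in B_\beta$. Set
$$M=2+\lfloor2/\eta\rfloor,\qquad\delta=13M\varepsilon/\eta.$$
We claim that, for any family of at most $M$ such functions $y_i$, some root $a$ of $P$
satisfies
\begin{equation}\label{e:match}
\sum_i|y_i(\bar w',a)|<\delta.
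\end{equation}

The functions $Y_1=\delta+2\sum_i\min\{y_i,0\}$ and $Y_2=\min\{Y_1,\sum_iy_i\}$ lie in
$\mathcal T_{2M}$, and
$$Y_1-Y_2=\Big(\delta-\sum_i|y_i|\Big)^+.$$
For $u=\bar v'$, the sum of $Y_1-Y_2$ over the roots is at least
$\eta D\delta=13MD\varepsilon$. By \eqref{e:res}, for $u=\bar w'$ it is at least
$MD\varepsilon>0$. This proves the claim.

\subsubsection*{Step 3: Matching all values}

Put $\beta'=\beta-2\delta/\eta$. Call a disc $\{b:\bar w'(b-a)\ge\beta'\}$ \emph{heavy}
if it contains at least $\eta D/2$ roots of $P$. Distinct discs of this form are
disjoint, so at most $2/\eta$ of them are heavy. Let $w_i$ be the restrictions to $K$ of
the valuations $\bar w'_{a,\beta'}$ of the heavy discs. We claim that there is an $i$
with $\dist(w_i,v_{\beta'})\le\delta$.

Suppose not. For each $i$, choose $f_i$ with
$|w_i(f_i)-v_{\beta'}(f_i)|>\delta\deg f_i$. Apply Step 2 to the functions
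$y_{P,\beta}$, $y_{P,\beta'}$ and all $y_{f_i,\beta'}$, and let $a$ be the resulting
root. By \eqref{e:roots}, we have $v_\beta(P)-v_{\beta'}(P)\ge\eta D(\beta-\beta')$. So
\eqref{e:match} gives
$$\bar w'_{a,\beta}(P)-\bar w'_{a,\beta'}(P)>\eta D(\beta-\beta')-\delta D
=\tfrac12\eta D(\beta-\beta').$$
By \eqref{e:gauss}, the left side is at most $\beta-\beta'$ times the number of roots in
the disc $\{b:\bar w'(b-a)\ge\beta'\}$. This disc is therefore heavy, say with index $i$.
Then $|y_{f_i,\beta'}(\bar w',a)|>\delta$, contrary to \eqref{e:match}.

Take $w=w_i$ as in the claim. It extends $w'$. By \eqref{e:vbeta},
$$\dist(w,v)\le\delta+\rho-\beta'=\delta+\varepsilon+2\delta/\eta=C_\eta\varepsilon.$$
Lemma \ref{l:fib}(1) gives $A(w)\le A(w')+\beta'\le A(w')+\rho$. \qed

\subsection{Proof of Proposition \ref{p:affine}}

We use induction on $n$. The case $n=1$ is clear, so let $n\ge2$.

\subsubsection*{Step 1: Passing to $n-1$ variables}

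Let $\rho-\varepsilon_0\le\beta<\rho$. By \eqref{e:vbeta} and \eqref{e:calm}, we have
$\dist(v_\beta,v)\ge(\rho-\beta)/C$. So some nonconstant $P$ satisfies
$$v(P)-v_\beta(P)\ge\frac{\rho-\beta}{2C}\deg P.$$
Each term in \eqref{e:roots} is at most $\rho-\beta$. Hence $(*)$ holds with
$\eta=1/(2C)$.

Let $\varepsilon=\dist(w',v')$ be small and positive, and let $w$ be given by
Proposition \ref{p:lift}. Then
$$A(w')+\rho\ge A(w)\ge A(v)-CC_\eta\varepsilon\ge A(v')+\rho-CC_\eta\varepsilon.$$
Thus $v'$ satisfies the hypotheses of the proposition, and by induction it has rational
rank $n-1$. By (V2), it is monomial on some model, in functions
$y_1,\dots,y_{n-1}\in K'$ with independent weights $\alpha_i$. Its value group is
$\Gamma'=\bigoplus\mathbb Z\alpha_i$.

Assume from now on that $v$ also has rational rank $n-1$. We derive a contradiction.

\subsubsection*{Step 2: The values of $v$ have bounded denominators}

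The valuations $\bar v$ and $\bar v'$ have the same value group $\Q\Gamma'$ and the same
residue field $k$. So for each $a\in\overline{K'}$ there is $b\in\overline{K'}$ with
$\bar v(z-a-b)>\bar v(z-a)$. Thus the supremum $\rho$ is not attained.

Given a nonzero $f\in k[x]$, we can therefore choose $\beta<\rho$ such that $B_\beta$
contains no root of $f$. Then $v(f)=\bar v'(f(a))$ for all $a\in B_\beta$.

Let $G$ be the group of automorphisms of $\overline{K'}/K'$ that preserve $\bar v'$. Its
fixed field $H$ is the henselization of $K'$, and has value group $\Gamma'$
\cite[Section 5.2]{EP}. Take $P$ as in $(*)$. The $G$-translates of $B_\beta$ are equal or
disjoint, and each contains at least $\eta\deg P$ roots of $P$. So there are at most
$1/\eta$ of them.

Let $a$ be the arithmetic mean of the roots of $P$ in $B_\beta$. It lies in $B_\beta$,
because $\bar v'$ is trivial on $\Q$. It is fixed by the stabilizer of $B_\beta$, so
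$[H(a):H]\le1/\eta$. The ramification index is at most the degree. With
$M=\lfloor1/\eta\rfloor!$, we conclude that $Mv(f)\in\Gamma'$.

\subsubsection*{Step 3: Counting the values}

For nonzero $f\in k[x]$, write $Mv(f)=\langle\alpha,m\rangle$ with
$m\in\mathbb Z^{n-1}$. We claim that
\begin{equation}\label{e:exp}
|m_i|\le C_1\deg f\qquad(1\le i\le n-1),
\end{equation}
with $C_1$ independent of $f$.

Let $w'_\varepsilon$ be the monomial valuation obtained from $v'$ by replacing
$\alpha_i$ with $\alpha_i+\varepsilon$. On $k[x']$ we have
$v'\le w'_\varepsilon\le(1+\varepsilon/\alpha_i)v'$. By (V3), this gives
$\dist(w'_\varepsilon,v')\le\varepsilon A(v')/\alpha_i$. Proposition \ref{p:lift}
provides extensions $w_\varepsilon$ with $\dist(w_\varepsilon,v)\le C_2\varepsilon$. In
particular $w_\varepsilon\to v$ pointwise on $K$.

Since the residue field of $v$ is $k$, there is $c\in k^*$ with $v(f^My^{-m}-c)>0$. The
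same inequality holds for $w_\varepsilon$ when $\varepsilon$ is small. Then
$Mw_\varepsilon(f)=\langle\alpha,m\rangle+\varepsilon m_i$, and so
$$\varepsilon|m_i|=M|w_\varepsilon(f)-v(f)|\le MC_2\varepsilon\deg f.$$
This proves \eqref{e:exp}.

Consequently $v$ takes $O(D^{n-1})$ values on the nonzero polynomials of degree at most
$D$. On the other hand, the graded pieces of the filtration defined by $v$ have
dimension at most one over the residue field $k$. So the number of these values is
$\binom{D+n}{n}$. This is a contradiction for large $D$. \qed

\subsection{Proof of Proposition \ref{p:dual}}

Write $v=v_\alpha$, $\varphi=\varphi_h$ and $\gamma=-v(\log|s|_h)$. Let $\mathcal K$ be
the field of meromorphic germs at $o$. For a meromorphic germ $\xi\in\mathcal K^r$ of
$E^*$, put $\nu(\xi)=v(\log N(\xi))$, with $\nu(0)=\infty$. By Lemma \ref{l:dict},
$$\nu(f\xi)=v(f)+\nu(\xi),\qquad\nu(\xi+\xi')\ge\min\{\nu(\xi),\nu(\xi')\}.$$
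When $\xi(s)\ne0$, put $\theta(\xi)=\nu(\xi)-v(\xi(s))$. This is unchanged when $\xi$ is
multiplied by an element of $\mathcal K^*$, and $\theta(\xi)\le\gamma$. It suffices to
show that $\sup\theta=\gamma$ and that the supremum is attained.

\subsubsection*{Step 1: Some $\xi$ has $\theta(\xi)\ge\gamma-rA(v)$}

Let $\mathcal B$ be the set of holomorphic sections $\sigma$ on a small polydisc $U$
with $\int_U|\sigma|_{\hat h}^2\le1$. It is locally uniformly bounded, because
$|\sigma|\lesssim|\sigma|_{\hat h}$. By Lemmas \ref{l:dc}(1) and \ref{l:hat}(1),
$$\sup_{\sigma_i\in\mathcal B}|\det(\sigma_1,\dots,\sigma_r)|\gtrsim e^{(r+1)\varphi}
\quad\text{almost everywhere}.$$

The values of $v$ on $\cO_o\setminus\{0\}$ form a closed discrete subset of
$[0,\infty)$. Choose $\sigma_1,\dots,\sigma_r\in\mathcal B$ for which
$b=v(\det(\sigma_1,\dots,\sigma_r))$ is minimal. By Lemma \ref{l:schwarz}, the supremum
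above is $\lesssim e^{b\ell}$ near $o$. Hence $b\le(r+1)v(\varphi)$. Also Lemma
\ref{l:dict}(1) gives
$$v(\log|\sigma_i|_h)\ge v(\varphi)-A(v).$$

Let $\xi_1,\dots,\xi_r\in\mathcal K^r$ be the dual basis. Cramer's rule and Lemma
\ref{l:dc}(1) give
$$N(\xi_i)\lesssim
\frac{e^\varphi\prod_{j\ne i}|\sigma_j|_h}{|\det(\sigma_1,\dots,\sigma_r)|}.$$
Therefore $\nu(\xi_i)\ge-v(\varphi)-(r-1)A(v)$. Since $s=\sum\xi_i(s)\sigma_i$, there is
an $i$ with $-\gamma\ge v(\xi_i(s))+v(\varphi)-A(v)$. For this $i$ we get
$\theta(\xi_i)\ge\gamma-rA(v)$.

\subsubsection*{Step 2: Removing the error by ramified covers}

For an integer $M\ge1$, let $\pi(y,\zeta)=(y_1^M,\dots,y_d^M,\zeta)$. The valuation
$v_{\alpha/M}$ lies over $v$ and has log discrepancy $A(v)/M$. Apply Step 1 to $\pi^*h$
and $\pi^*s$, using Lemma \ref{l:dict}(4). After normalizing, we obtain a meromorphic germ
$\xi'$ with $\xi'(\pi^*s)=1$ and
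$$v_{\alpha/M}\big(\log(\pi^*N)(\xi')\big)\ge\gamma-rA(v)/M.$$
The deck transformations preserve $\pi^*N$, $\pi^*s$ and $v_{\alpha/M}$. So the average
of $\xi'$ over the deck group has the same two properties. This average equals
$\pi^*\xi$ for some $\xi\in\mathcal K^r$, and $\theta(\xi)\ge\gamma-rA(v)/M$. Letting
$M\to\infty$ gives $\sup\theta=\gamma$.

\subsubsection*{Step 3: Leading terms}

Call nonzero vectors $\xi_1,\dots,\xi_l\in\mathcal K^r$ \emph{orthogonal} if
$$\nu\Big(\sum f_i\xi_i\Big)=\min_i\,(v(f_i)+\nu(\xi_i))
\quad\text{for all }f_i\in\mathcal K.$$
Such vectors are linearly independent. Fix a maximal orthogonal family. Clearing
denominators, we may assume that its members are holomorphic.

Let $\kappa$ be the field of meromorphic germs in $\zeta$ alone. Since the $\alpha_j$ are
independent, each $f\in\mathcal K^*$ has a leading term $cy^m$, with $c\in\kappa^*$,
$m\in\mathbb Z^d$ and $v(f-cy^m)>v(f)$.

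Let $\xi\ne0$ be holomorphic. By maximality, $\nu(\xi-\sum f_i\xi_i)>\nu(\xi)$ for some
$f_i\in\mathcal K$. Keeping only the terms of lowest value, we obtain
\begin{equation}\label{e:lead}
\nu\Big(\xi-\sum_{i\in I}c_iy^{m_i}\xi_i\Big)>\nu(\xi),\qquad
\langle\alpha,m_i\rangle+\nu(\xi_i)=\nu(\xi),
\end{equation}
with $I\ne\emptyset$, $c_i\in\kappa^*$ and $m_i\in\mathbb Z^d$. We claim that all entries
of the $m_i$ are at least $-C_0$, where the integer $C_0$ is independent of $\xi$.

Multiplying by a function of $\zeta$, we may assume that the $c_i$ are holomorphic. Let
$m$ be the entrywise minimum of the $m_i$. The differences $m_i-m_{i'}$ are determined by
the numbers $\nu(\xi_{i'})-\nu(\xi_i)$, so the vectors $m_i-m$ lie in a fixed finite set.
Thus
$$\omega=\sum_{i\in I}c_iy^{m_i-m}\xi_i$$
is holomorphic, and $\nu(\omega)\le C$ with $C$ independent of $\xi$.

Define $\nu_\varepsilon$ like $\nu$, with $\alpha_j$ replaced by $\alpha_j+\varepsilon$.
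By Lemma \ref{l:dict}(3),
$$\nu\le\nu_\varepsilon\le(1+\varepsilon/\alpha_j)\nu
\quad\text{on holomorphic germs}.$$
In particular $\nu_\varepsilon\to\nu$ pointwise on $\mathcal K^r$. For small
$\varepsilon>0$, the strict inequality in \eqref{e:lead} therefore holds for
$\nu_\varepsilon$, and so $\nu_\varepsilon(\xi)=\nu_\varepsilon(y^m\omega)$. If $m^{(j)}$
is the $j$-th entry of $m$, then
$$0\le\nu_\varepsilon(\xi)-\nu(\xi)
=\varepsilon m^{(j)}+\nu_\varepsilon(\omega)-\nu(\omega)
\le\varepsilon\big(m^{(j)}+C/\alpha_j\big).$$
This proves the claim.

\subsubsection*{Step 4: The supremum is attained}

Let $Z(t)$ be the number of $m\in\mathbb Z_{\ge0}^d$ with $\langle\alpha,m\rangle\le t$.
It is asymptotic to a positive multiple of $t^d$. Let $V_t\subset\kappa[y]^r$ consist of
the vectors whose entries involve only these monomials. Then
$\dim_\kappa V_t=rZ(t)$, and every element of $V_t$ is a $\kappa$-multiple of a
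holomorphic germ. Since $N(\xi)\gtrsim e^\varphi|\xi|$, we have $\nu\le t+v(\varphi)$ on
$V_t\setminus\{0\}$.

The function $\nu$ filters $V_t$ by $\kappa$-subspaces. By Step 3, the dimension of the
graded piece of level $b$ is at most the number of pairs $(i,m)$ such that all entries of
$m$ are at least $-C_0$ and $\langle\alpha,m\rangle+\nu(\xi_i)=b$. Summing over $b$ gives
$$rZ(t)\le lZ(t+C')$$
for a constant $C'$. Letting $t\to\infty$, we find $l=r$.

Every $\xi$ can thus be written as $\sum f_i\xi_i$, and then
$$v(\xi(s))\ge\min_i\big(v(f_i)+v(\xi_i(s))\big)
\ge\nu(\xi)-\max_{i:\,\xi_i(s)\ne0}\theta(\xi_i).$$
So the supremum of $\theta$ is attained at one of the $\xi_i$. \qed

\subsection{Proof of Proposition \ref{p:div}}

We work on a polydisc with $D=\{y=0\}$, where $y$ is one coordinate. Write $v=\ord_D$,
$a=v(\varphi_h)$ and $\varphi'=\varphi_h-a\log|y|$. By Lemma \ref{l:schwarz}, $\varphi'$
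is psh, and $v(\varphi')=0$.

For $b\in\mathbb R$, let $\mathcal M_b$ be the sheaf of holomorphic sections $s$ for which
$$W_s=|s|_{\hat h}^2|y|^{2(a-b-1)}=|s|_h^2e^{-2\varphi'}|y|^{-2b-2}$$
is locally integrable. It is the inverse image, under multiplication by a power of $y$,
of a sheaf as in Lemma \ref{l:hat}(2). So it is coherent. By Lemma \ref{l:dict}(1), its
germs at points of $D$ satisfy $v(\log|s|_h)\ge b$.

Conversely, let $s$ be a germ at $x\in D$ with $b'=v(\log|s|_h)>b$. Lemma
\ref{l:schwarz}, applied to $\psi_s$, gives $|s|_h\lesssim|y|^{b'}e^{-\varphi'}$. Thus
$$W_s\lesssim|y|^{2(b'-b)-2}e^{-4\varphi'}.$$
The first factor lies in $L^{1+\varepsilon}$ for some $\varepsilon>0$. Apply Lemma
\ref{l:dem} to $\varphi'$ with $m\ge2$ large. Since $v(\varphi'_m)\le v(\varphi')=0$, one
of the functions $g=g_l$ has $v(g)=0$. Moreover $|g|^2e^{-4\varphi'}$ lies in $L^{m/2}$
near $x$. H\"older's inequality gives $gs\in\mathcal M_{b,x}$.

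Choose an integer $j\ge\max\{0,a+b\}$, and put $\mathcal M'_b=\mathcal M_b+y^j\cO(E)$.
Every holomorphic $s$ has $v(\log|s|_h)\ge-a$. So the germs of $\mathcal M'_b$ still
satisfy $v(\log|s|_h)\ge b$.

Let $\mathcal G_b\subset\cO(E)$ be the double dual of $\mathcal M'_b$. It is coherent, and
its stalk is the intersection of the localizations of $\mathcal M'_{b,x}$ at the primes
of height one. Since $y^j\cO(E)\subset\mathcal M'_b$, only the prime $(y)$ imposes a
condition. So for $x\in D$,
$$\mathcal G_{b,x}=\{s\in\cO(E)_x:gs\in\mathcal M'_{b,x}
\text{ for some }g\in\cO_x\text{ with }v(g)=0\}.$$
We have shown that $\mathcal F_b\subset\mathcal G_b\subset\mathcal F_c$ whenever $b>c$.
Hence $\mathcal F_c$ is the increasing union of the coherent sheaves
$\mathcal G_{c+1/i}$, $i\geq1$. It is coherent by the strong Noetherian property. \qed

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{t:val}}

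Suppose that $v$ is monomial on a projective model $(Y,D)$. Write $K_{Y/S}+D$ as a
difference of two globally generated divisors. This gives nonzero ideals
$\mathfrak a,\mathfrak b\subset R$ with $w(K_{Y/S}+D)=w(\mathfrak a)-w(\mathfrak b)$ for
all $w$. This quantity is at most $A(w)$, with equality for $w=v$. So \eqref{e:lip} holds
with $C=v(\mathfrak a)+v(\mathfrak b)$.

Conversely, assume \eqref{e:lip}. We reduce to affine space, in the manner of
\cite[Section 7]{JM12}. By (V2), the field $k_v$ has a finite transcendence basis over the
residue field of the center of $v$. Lift this basis to rational functions, and choose a
model $Y$ on which they define morphisms to $\mathbb P^1$. If $P$ is the center of $v$ on
$Y$, then $k_v$ is algebraic over $k=k(P)$. By (V1), condition \eqref{e:lip} holds on
$\cO_{Y,P}$ for $A_Y$, with a new constant.

Identify $\widehat\cO_{Y,P}$ with $k[[x_1,\dots,x_d]]$. This ring is also the completion
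of $k[x]$ at the origin. By (V3), we may identify the valuations of finite log discrepancy
centered at the closed points of the three local rings.

Let $c=\min_iv(x_i)>0$. Let $w$ be a valuation of $k(x)$ with $A(w)<\infty$ and
$\varepsilon=\dist(w,v)\le c/4$. Then $w(x_i)\ge c/2$, so $w$ extends to $k[[x]]$. Given a
nonzero nonunit $f\in k[[x]]$, let $f_0$ be the sum of its terms of degree at most
$4v(f)/c$. Both $v(f-f_0)$ and $w(f-f_0)$ exceed $2v(f)$. Hence $v(f_0)=v(f)$, and
$$|w(f_0)-v(f)|\le(4\varepsilon/c)\,v(f)\le v(f).$$
It follows that $w(f)=w(f_0)$. Therefore $|w-v|\le(4\varepsilon/c)v$ on $k[[x]]$. Thus
\eqref{e:lip} implies \eqref{e:calm} for the valuation $v$ of $k(x)$.

Extend $v$ to $\bar k(x)$. The extension has residue field $\bar k$. It satisfies
\eqref{e:calm} by Lemma \ref{l:fib}(3), since restriction to $k(x)$ does not increase
$\dist$. By Proposition \ref{p:affine}, its rational rank is $d$. So $v$ has rational rank
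$d=\dim\cO_{Y,P}$, and it is quasi-monomial by (V2). \qed

\subsection{Proof of Theorem \ref{t:vol}}

By Lemma \ref{l:dc}, $u=\log|s|_h=\psi_s-\varphi_h+O(1)$ lies in $\mathcal D$. Put
$\gamma=\|u^+\|$, so that $\gamma=2/p_o(s)\in(0,\infty)$. By Lemma \ref{l:dict}(1),
$$\gamma A(w)\ge w(\varphi_h)-w(\psi_s)$$
for all $w$ with $A(w)<\infty$, with equality for some $v$ with $A(v)=1$. If
$(1-\varepsilon)v\le w\le(1+\varepsilon)v$ on $\cO_o$, then Lemma \ref{l:dict}(3) gives
$$\gamma A(w)\ge\gamma A(v)-\varepsilon\big(v(\varphi_h)+v(\psi_s)\big).$$
The ring $\cO_o$ is excellent and regular. So $v$ is quasi-monomial by Theorem
\ref{t:val}.

Choose a projective model on which $v$ is monomial with independent weights
$\alpha_1,\dots,\alpha_d$. It defines a modification $\pi$ of a neighborhood of $o$. By
properness, the closure of the center of $v$ contains a closed point over $o$. Take
holomorphic coordinates $(y,\zeta)$ at this point, where the $y_i$ define the $d$
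divisors through the center. Then $v(f)=v_\alpha(f\circ\pi)$ for $f\in\cO_o$. If $J$ is
the Jacobian of $\pi$, then (V1) gives
\begin{equation}\label{e:one}
\sum_i\alpha_i+v_\alpha(J)=1.
\end{equation}

By Lemma \ref{l:dict}(4) and Proposition \ref{p:dual}, there is a holomorphic germ $\xi$
of $\pi^*E^*$ such that $f=\xi(\pi^*s)$ is nonzero and
$$v_\alpha\big(\log(\pi^*N)(\xi)\big)=v_\alpha(f)+\gamma.$$
Let $f_0(\zeta)y^m$ and $J_0(\zeta)y^{m'}$ be the leading terms of $f$ and $J$. Choose a
small closed ball $W$ near $\zeta=0$ on which $f_0J_0$ has no zero. (If $d=n$, the factor
$W$ is omitted.) Put
$$S_t=\{y:e^{-\alpha_it-1}<|y_i|<e^{-\alpha_it}\text{ for all }i\}\times W.$$
For large $t$ we have $\pi(S_t)\subset V$, and on $S_t$,
$$|f|\asymp e^{-tv_\alpha(f)},\qquad|J|\asymp e^{-tv_\alpha(J)},\qquad
(\pi^*N)(\xi)\lesssim e^{-t(v_\alpha(f)+\gamma)}.$$
The last estimate comes from Lemma \ref{l:schwarz}.

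Hence $|s|_h>ce^{\gamma t}$ almost everywhere on $\pi(S_t)$, with $c>0$ independent of
$t$. Since $\pi$ is injective off a null set, \eqref{e:one} gives
$$\mu(\pi(S_t))=\int_{S_t}|J|^2\asymp e^{-2t}.$$
Taking $\lambda=ce^{\gamma t}$ proves the theorem. \qed

\subsection{Proof of Theorem \ref{t:open}}

Let $0\ne s\in\cE^p(h)_o$. If $p_o(s)<\infty$, then Theorem \ref{t:vol} gives
$$\int_V|s|_h^{p_o(s)}\gtrsim\int^\infty\frac{d\lambda}\lambda=\infty$$
for every small neighborhood $V$ of $o$. So in all cases $p<p_o(s)$, and
$s\in\cE^q(h)_o$ for some $q>p$. This proves the first equality.

For the second, choose $m$ with $1/q+1/(2m)\le1/p$. Let $g_l$ be the functions of Lemma
\ref{l:dem} for $\varphi_h$. The psh functions $\varphi_{h_j}$ increase to $\varphi_h$
almost everywhere. The scalar strong openness theorem for increasing sequences
(\cite[Section 5.1]{GZ14}, see also \cite{Le}) gives
$$\bigcup_j\cI(2m\varphi_{h_j})=\cI(2m\varphi_h).$$
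So for large $j$, all $g_l$ lie in $\cI(2m\varphi_{h_j})_o$. Since
$e^{m\varphi_h}\lesssim\max|g_l|$, the function $e^{\varphi_h-\varphi_{h_j}}$ then lies in
$L^{2m}$ near $o$. Lemma \ref{l:dc}(3) and H\"older's inequality give
$s\in\cE^p(h_j)_o$. The reverse inclusion is clear. \qed

\subsection{Proof of Theorem \ref{t:coh}}

We work on polydiscs $U'\Subset U$ over which $E$ is trivial. It suffices to construct,
for each $q>p$, a coherent sheaf $\mathcal S_q$ on $U'$ with
\begin{equation}\label{e:sand}
\bigcup_{q'>q}\cE^{q'}(h)\subset\mathcal S_q\subset\cE^p(h).
\end{equation}
Indeed, Theorem \ref{t:open} then gives $\cE^p(h)=\sum_{j\ge1}\mathcal S_{p+1/j}$. This
sum is coherent by the strong Noetherian property.

Choose $m$ with $1/q+1/(2m)\le1/p$. Let $\varphi_m$ be the approximation of
$\varphi=\varphi_h$ from Lemma \ref{l:dem}. Take a log resolution $\pi:Y\to U'$ of the
ideal $(g_l)$, whose divisor has finitely many smooth connected components $D_i$. In local
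coordinates, $\varphi_m\circ\pi=\sum a_i\log|y_i|+O(1)$, and the Jacobian $J$ is a unit
times $\prod y_i^{k_i}$.

Let $\mathcal S_q$ be the sheaf of sections $s$ such that
\begin{equation}\label{e:cond}
q\big(\ord_{D_i}(\psi_s\circ\pi)-a_i\big)+2k_i+2>0\quad\text{along each }D_i.
\end{equation}
We have
$$\ord_{D_i}(\psi_s\circ\pi)=\ord_{D_i}(\log|\pi^*s|_{\pi^*h})+\ord_{D_i}(\varphi\circ\pi),$$
and the last term is constant along $D_i$. So $\mathcal S_q$ is the direct image of a
finite intersection of sheaves as in Proposition \ref{p:div}. It is therefore coherent.

Suppose that $s$ satisfies \eqref{e:cond}. Applying Lemma \ref{l:schwarz} to one divisor
after another, we get locally
$$\psi_s\circ\pi\le\sum_i\ord_{D_i}(\psi_s\circ\pi)\log|y_i|+O(1).$$
Since $\pi$ is proper, a change of variables shows that $e^{\psi_s-\varphi_m}$ is locally
in $L^q$. Also $e^{\varphi_m-\varphi}\in L^{2m}$. By H\"older's inequality,
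$|s|_h\asymp e^{\psi_s-\varphi}$ is locally in $L^p$.

Conversely, let $|s|_h$ be locally in $L^{q'}$ with $q'>q$. Since
$\varphi\le\varphi_m+O(1)$, the function $e^{q'(\psi_s-\varphi_m)\circ\pi}|J|^2$ is
locally integrable. Lemma \ref{l:dict}(1) gives
$$q'\big(\ord_{D_i}(\psi_s\circ\pi)-a_i\big)+2k_i+2\ge0.$$
As $q<q'$ and $2k_i+2>0$, this implies \eqref{e:cond}. This proves \eqref{e:sand}. \qed

\subsection{Proof of Corollary \ref{c:app}}

The coherent sheaves $\cE^{p+1/j}(h)$ increase to $\cE^p(h)$, so the sequence is
stationary over relatively compact sets. By Theorem \ref{t:open}, the set
$\{x:p_x(s)\le p\}$ is the support of the class of $s$ in the coherent sheaf
$\cO(E)/\cE^p(h)$. Hence it is analytic. \qed

\begin{thebibliography}{99}

\bibitem{BGMSYZ} S. Bao, Q. Guan, Z. Mi, X. Sun, Z. Yuan and X. Zhou, Zhou valuations,
asymptotic jumping numbers and quasi-monomiality, arXiv:2612.49227.

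\bibitem{BGY} S. Bao, Q. Guan and Z. Yuan, Boundary points, minimal $L^2$ integrals and
concavity property, arXiv:2203.01648.

\bibitem{Be98} B. Berndtsson, Prekopa's theorem and Kiselman's minimum principle for
plurisubharmonic functions, Math. Ann. 312 (1998), 785--792.

\bibitem{Be13} B. Berndtsson, The openness conjecture for plurisubharmonic functions,
arXiv:1305.5781.

\bibitem{BP} B. Berndtsson and M. P\u{a}un, Bergman kernels and the pseudoeffectivity of
relative canonical bundles, Duke Math. J. 145 (2008), 341--378.

\bibitem{BFJ} S. Boucksom, C. Favre and M. Jonsson, Valuations and plurisubharmonic
singularities, Publ. Res. Inst. Math. Sci. 44 (2008), 449--494.

\bibitem{De} J.-P. Demailly, Complex analytic and differential geometry, online book.

\bibitem{DK} J.-P. Demailly and J. Koll\'ar, Semi-continuity of complex singularity
exponents and K\"ahler--Einstein metrics on Fano orbifolds, Ann. Sci. \'Ecole Norm. Sup.
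34 (2001), 525--556.

\bibitem{DS} J.-P. Demailly and H. Skoda, Relations entre les notions de positivit\'es de
P. A. Griffiths et de S. Nakano pour les fibr\'es vectoriels, Lecture Notes in Math. 822,
Springer, 1980, 304--309.

\bibitem{EP} A. J. Engler and A. Prestel, Valued fields, Springer, 2005.

\bibitem{FJ} C. Favre and M. Jonsson, Valuations and multiplier ideals, J. Amer. Math.
Soc. 18 (2005), 655--684.

\bibitem{Gu} Q. Guan, A sharp effectiveness result of Demailly's strong openness
conjecture, Adv. Math. 348 (2019), 51--80.

\bibitem{GZ14} Q. Guan and X. Zhou, Strong openness conjecture and related problems for
plurisubharmonic functions, arXiv:1401.7158.

\bibitem{GZ15} Q. Guan and X. Zhou, A proof of Demailly's strong openness conjecture,
Ann. of Math. 182 (2015), 605--616.

\bibitem{Hi} P. H. Hiep, The weighted log canonical threshold, C. R. Math. Acad. Sci.
Paris 352 (2014), 283--288.

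\bibitem{In} T. Inayama, Singular Hermitian metrics with isolated singularities,
arXiv:2111.05172.

\bibitem{JM12} M. Jonsson and M. Musta\c{t}\u{a}, Valuations and asymptotic invariants
for sequences of ideals, Ann. Inst. Fourier 62 (2012), 2145--2209.

\bibitem{JM14} M. Jonsson and M. Musta\c{t}\u{a}, An algebraic approach to the openness
conjecture of Demailly and Koll\'ar, J. Inst. Math. Jussieu 13 (2014), 119--144.

\bibitem{Le} L. Lempert, Modules of square integrable holomorphic germs, in: Analysis
meets geometry, Birkh\"auser, 2017, 311--333.

\bibitem{Li} Z. Liu, A Demailly-type approximation of singular Finsler metrics,
arXiv:2609.22996.

\bibitem{LXYZ} Z. Liu, B. Xiao, H. Yang and X. Zhou, Multiplier submodule sheaves and a
problem of Lempert, arXiv:2111.13452.

\bibitem{LZ} Z. Liu and X. Zhang, From the optimal $L^2$-estimates $(p,n)$ and
$(n,p)$-forms to uniform Griffiths $p$-positivity via convolution and restriction,
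arXiv:2610.28236.

\bibitem{Na} A. M. Nadel, Multiplier ideal sheaves and K\"ahler--Einstein metrics of
positive scalar curvature, Ann. of Math. 132 (1990), 549--596.

\bibitem{OT} T. Ohsawa and K. Takegoshi, On the extension of $L^2$ holomorphic functions,
Math. Z. 195 (1987), 197--204.

\bibitem{Ta} M. Takakura, A generalized $L^2$ division theorem and the strong openness
property of multiplier ideal sheaves, arXiv:2609.36420.

\bibitem{Te} M. Temkin, Metrization of differential pluriforms on Berkovich analytic
spaces, in: Nonarchimedean and tropical geometry, Springer, 2016, 195--285.

\bibitem{Wu} J. Wu, Finite Gram scalarization and further properties of multiplier
submodule sheaves, arXiv:2608.08620.

\bibitem{Xu} C. Xu, A minimizing valuation is quasi-monomial, Ann. of Math. 191 (2020),
1003--1030.

\end{thebibliography}

\end{document}
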